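\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\C{\mathcal C}
\def\U{\mathcal U}
\def\J{\mathcal J}
\def\G{\mathcal G}
\def\Ex{\mathcal E}
\def\m{\mathsf m}
\def\cp{\operatorname{cap}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Exact formulas for Brownian non-intersection probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute the law of the extremal distance across the complement of $k$
independent Brownian upcrossings of an annulus. For upcrossings, this turns the
up-to-constants estimates of Lawler, Schramm and Werner into asymptotic
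formulas, with an explicit constant and the exact order of the error. The
formulas hold for all moments $\lambda\ge-1/24$, and this range is optimal.
For instance, two upcrossings of $\{1<|z|<e^r\}$ fail to disconnect its boundary
circles with probability asymptotic to $15\sqrt3\,\pi^{-3}r^2e^{-2r/3}$.
\end{abstract}

\section{Introduction}

The intersection exponents of planar Brownian motion were determined by Lawler,
Schramm and Werner \cite{LSW1,LSW2,LSW3,LSWan}. With
$\nu_\lambda=\sqrt{24\lambda+1}$, they are
\[ \xi(k,\lambda)=\frac{(\nu_k+\nu_\lambda-2)^2-4}{48}. \]
In \cite{LSW}, the same authors estimated the probabilities themselves. Let
$\C_r$ be the circle of radius $e^r$ about $0$. Given two Brownian paths from
$\C_0$ to $\C_r$, let $Z_r$ be the probability that a third one avoids them.
The main theorem of \cite{LSW} says that $a_r(\lambda)=\E[Z_r^\lambda]$ is within
constant factors of $e^{-r\xi(2,\lambda)}$, uniformly for
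$0<\lambda\le\lambda_0$. It is deduced from the same estimate for a conformally
invariant quantity $b_r(\lambda)$, in which each path is replaced by its
\emph{upcrossing}, the part after its last visit to $\C_0$. The purpose of the
present paper is to compute these conformally invariant quantities.

Take $k$ independent upcrossings of the annulus between $\C_0$ and $\C_r$. Call
a component $O$ of their complement a \emph{channel} if its boundary contains an
arc of each circle. Let $L(O)$ be $\pi$ times the extremal distance between these
arcs in $O$, and put
\[ Q_r(k,\lambda)=r^{-k}\,\E\Big[\sum_O e^{-\lambda L(O)}\Big]. \]
The quantity $b_r(\lambda)$ is defined like $Q_r(2,\lambda)$, but keeps only the
channel with the smallest $L(O)$. Define
\[ R(x)=\frac{\Gamma(x+\frac12)\Gamma(x+\frac56)}{\Gamma(x+\frac13)\Gamma(x+1)},
\qquad
A(\lambda)=\prod_{j\ge0}\frac{R((\nu_\lambda+2j)/6)}{R((1+2j)/6)}, \]
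\[ C(k,\lambda)=\Big(\frac8{\pi^2}\Big)^{k}\,
\frac{\nu_k+\nu_\lambda-2}{4\sqrt3}\,A(k)A(\lambda). \]
The product telescopes when $\nu_\lambda$ is an odd integer: $A(0)=1$,
$A(1)=\sqrt3\pi/4$ and $A(2)=15\pi/32$.

\begin{theorem}\label{main}
Let $k\ge2$, $\lambda\ge-1/24$ and
$\xi'=\min\{\xi(k+2,\lambda),\xi(k,\lambda+2)\}$. There is an explicit constant
$C'(k,\lambda)\ne0$ such that, as $r\to\infty$,
\[ Q_r(k,\lambda)=C(k,\lambda)\,e^{-r\xi(k,\lambda)}
   +\big(C'(k,\lambda)+o(1)\big)e^{-r\xi'} . \]
The second term is $O(e^{-r\xi'})$ uniformly for $-1/24\le\lambda\le\lambda_0$.
If $\lambda<-1/24$, then $r^{-1}\log Q_r(k,\lambda)\to+\infty$.
\end{theorem}

The value of $C'$ is given in Section \ref{s.prob}. Let $Z_r^*$ be defined like
$Z_r$, with all three paths replaced by their upcrossings.

\begin{corollary}\label{cor}
Uniformly for $-1/24\le\lambda\le\lambda_0$, both $b_r(\lambda)$ and
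$r^{-2}(8r/\pi^2)^{-\lambda}\,\E[(Z_r^*)^\lambda;Z_r^*>0]$ are equal to
\[ \frac{5\sqrt3}{2\pi^3}\,(5+\nu_\lambda)A(\lambda)\,
   e^{-r\xi(2,\lambda)}\big(1+O(e^{-r/2})\big). \]
Moreover,
\[ r^{-2}\,\P[Z_r^*>0]=\frac{15\sqrt3}{\pi^3}e^{-2r/3}
   -\frac{8\sqrt3}{\pi^2}e^{-5r/4}+O\big(e^{-r(47-\sqrt{97})/24}\big). \]
\end{corollary}

For $\lambda>0$, quantities like $e^{r\xi(2,\lambda)}b_r$ were known to converge
exponentially fast (see \cite{Lstrict,LSWan} and \cite[Section 6]{LSW}), but
neither the limit nor the rate was identified. The threshold $-1/24$ agrees with
Duplantier's predictions \cite{Dup}; see \cite{GMS} for the related almost sure
spectrum of SLE. The closest earlier result is the exact formula of Cai, Fu, Sun
and Xie \cite{CFSX} for $k=1$, $\lambda=0$. They use Liouville quantum gravity,
following \cite{ARS}, and they raise the problem of several paths. We use their
formula only in Section \ref{s.other}. We do not compute the limiting constant
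of $a_r$ itself, which depends on what the paths do before their last visit to
$\C_0$ and is not a conformal invariant.

Theorem \ref{main} comes from a formula that is valid for every $r$. Let
$\theta_t$ be the diffusion
\begin{equation}\label{sde0}
d\theta_t=\sqrt3\,dB_t+\tfrac12\cot\theta_t\,dt,
\end{equation}
started at $0$, instantaneously reflected there, and stopped at the hitting time
$\tau$ of $\pi$. Call its law $P$. Throughout the paper,
\[ h=\tfrac32y^2+\tfrac1{24}. \]
For $y>0$, let $P_y$ be $P$ weighted by $e^{-h\tau}$ and normalized. Under $P_y$,
let $X$ be the concatenation of independent copies of
$(\theta_{\tau-t})_{0\le t\le\tau}$. Put
\[ U(\theta,\ell)=-\frac53\sum_{n\ge1}\frac{n\cos2n\theta}{e^{2n\ell}-1},\qquad
\Xi_y(\ell)=E_y\exp\int_0^\infty U(X_t,\ell+t)\,dt, \]
\[ \eta(\ell)=e^{-\ell/12}\prod_{n\ge1}(1-e^{-2n\ell}),\qquad
\Ex(L)=\frac8\pi\sum_{n\ \mathrm{odd}}\frac1{n\sinh nL}, \]
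\[ \Psi_y[f]=\int_0^\infty e^{-3y^2\ell/2}\sqrt{\eta(\ell)}\;\Xi_y(\ell)\,
   f(\pi^2/\ell)\,d\ell . \]

\begin{theorem}\label{exact}
Let $k\ge1$ and let $f\ge0$ be measurable. With $s=2\pi^2/r$, put
$H(s)=(2\pi/r)^k\,\E[\sum_Of(L(O))]$. Then for all $y>0$,
\[ \int_0^\infty e^{-3y^2s/2}\,\eta(s/2)\,H(s)\,\frac{ds}s
   =\frac{\Psi_y[f]\,\Psi_y[\Ex^k]}{\Psi_y[1]^2}. \]
\end{theorem}

The main step is a trace formula (Section \ref{s.trace}) that reduces the annulus
to a half-strip. It is modelled on the fixed point formulas of Atiyah--Bott and
Ruelle \cite{AB,Ru}. Coefficients of conformal maps have been used in a related
way in \cite{BB,BJ}, and \cite{JSW} obtains annulus partition functions of loop
models from a formal spectral resolution. In Section \ref{s.law} we solve the
half-strip problem, by an exact form of the cascade argument of \cite{LW} and the
locality of $\mathrm{SLE}_6$. Diffusions like the one found there occur in
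\cite{Dub,Zh}. Section \ref{s.const} gives the constant and Section \ref{s.error}
the error term. The latter uses the Lam\'e heat equation and its series solutions
(see \cite{AL,FLNO}), and a difference equation suggested by the shift relations
for conformal blocks \cite{PT}. No result from conformal field theory is assumed.

\section{Preliminaries}

The letters $c,C$ without arguments denote positive constants. The variables
$\ell$ and $L$ are always related by $\ell L=\pi^2$.

\subsection{Excursions and packets}

Let $S=\R\times(0,\pi)$ and $S_+=(0,\infty)\times(0,\pi)$. Let $\mu$ be the
Brownian excursion measure on crossings of $S$ from the lower line to the upper
one, with mass $1/\pi$ per unit length. It is invariant under translations and
reversible, and its restrictions to subdomains are conformally invariant (see
\cite{LW} and \cite[Section 2]{LSW}). Consider a quadrilateral with one side on
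each line, at $\pi$-extremal distance $L$. By separation of variables, the
crossings that stay in it have mass
\[ \Ex(L)=\tfrac{16}\pi e^{-L}\big(1+\tfrac43e^{-2L}+\cdots\big). \]

A \emph{packet} $K$ is a $k$-tuple $(\gamma_1,\dots,\gamma_k)$ of crossings. Let
$D_K$ be the component of $S\setminus K$ containing $+\infty$. Write $K<K'$ if
$K'$ stays in $D_K$. In that case, let $L(K,K')$ be the $\pi$-extremal distance
between the two lines in the region between $K$ and $K'$. Otherwise put
$L(K,K')=\infty$. We always set $f(\infty)=0$. For $K$ in $S_+$, define $L(K)$
likewise, for the region between the left side of $S_+$ and $K$.

Let $\U$ be the set of continuous functions $F$ on the closed unit disk that are
univalent inside, have real coefficients, and satisfy $F(0)=0$, $F'(0)=1$. It is a
Polish space for the sup norm. Let $\phi_K:S_+\to D_K$ be the conformal map that
fixes $+\infty$ and sends the two corners to the rightmost endpoints of $K$. By
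Schwarz reflection,
\[ e^{-\phi_K(z)}=e^{-\cp(K)}F_K(e^{-z}) \]
for a real number $\cp(K)$ and some $F_K\in\U$. Conversely, each $F\in\U$ defines a
map $\phi_F:S_+\to S$ by $e^{-\phi_F(z)}=F(e^{-z})$. We put
$L(F,K)=L(\phi_F^{-1}(K))$ if $K$ stays in $\phi_F(S_+)$, and $L(F,K)=\infty$
otherwise. If $K$ is in $S_+$, then
\begin{equation}\label{comp}
\cp(\phi_F(K))=\cp(K),\qquad
F_{\phi_F(K)}=e^{\cp(K)}\,F\circ\big(e^{-\cp(K)}F_K\big).
\end{equation}
Also $\cp(K)\ge\pi^2/L(K)>0$, by the series law for extremal distance.

Let $\m=w\,\mu^{\otimes k}$, where $w\ge0$ is bounded and invariant under
translations and under the maps $\phi_F$. The main case is $w=1$. By translation
invariance, $\m$ is the image of $\bar\m\otimes ds$ under $(K,s)\mapsto K+s$, for a
measure $\bar\m$ on $\{\cp(K)=0\}$. Put $d(K)=\cp(K)-\min_j\cp(\gamma_j)$. Under
$\mu$, $\cp(\gamma)$ is distributed as $ds/\pi$, and
$\cp(K)\ge\max_j\cp(\gamma_j)$. Hence, for $h>0$, $F\in\U$ and $\cp(K)=0$,
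\begin{equation}\label{dom}
\bar\m[e^{-hd}]<\infty,\qquad\text{and}\qquad
L(F,K+s)<\infty\ \Longrightarrow\ s>d(K).
\end{equation}

\subsection{Lifting to the strip}

The annulus is conformally $S/s\Z$ with $s=2\pi^2/r$, and its excursion measure has
mass $2\pi/r$. Given $k$ crossings of the annulus and a channel, exactly one lift
of each crossing lies between two consecutive lifts of the channel. These lifts
form a packet $K$ with $K<K+s$. Conversely, if $K<K+s$, the region between $K$ and
$K+s$ projects bijectively onto a channel. Therefore, with $w=1$,
\begin{equation}\label{lift}
H(s)=s\,\bar\m\big[f(L(K,K+s))\big].
\end{equation}

\begin{lemma}\label{cont}
Let $f$ be continuous on $(0,\infty)$ and let $s>0$. For $\bar\m$-almost every $K$,
the map $(F,s')\mapsto f(L(F,K+s'))$ is continuous at $(F_K,s)$.
\end{lemma}

{\bf Proof.} If $K<K+s$, then $\phi_F^{-1}$ converges uniformly near $K+s$ as
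$F\to F_K$, and the extremal distances converge. If some point of $K+s$ is outside
$\overline{D_K}$, the map vanishes near $(F_K,s)$. One of these cases occurs
whenever $K\cap(K+s)=\emptyset$.

Suppose that $\gamma_j$ meets $\gamma_i+s$, where $i\ne j$. Right after the first
hit, $\gamma_j$ almost surely makes a closed loop around the hitting point. This
point of $K+s$ is then outside $\overline{D_K}$. If
$\gamma_j(t)=\gamma_j(t')+s$ with $t'<t$, apply the same argument at the first such
$t$, which is a stopping time. If $t'>t$, reverse time. \qed

\subsection{A few special functions}

Primes denote derivatives in $\theta$. Let
\[ \vartheta(\theta,\ell)=2e^{-\ell/4}\sin\theta\prod_{n\ge1}(1-e^{-2n\ell})
   (1-2e^{-2n\ell}\cos2\theta+e^{-4n\ell}) \]
be the Jacobi theta function, and put
\[ V=-\tfrac5{24}(\log\vartheta)''=\tfrac5{24}\sin^{-2}\theta+U. \]
We have $\partial_\ell\vartheta=\vartheta''/4$ and
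$\vartheta'(0,\ell)=2\eta(\ell)^3$. It follows that $\psi=\vartheta^{1/6}$ solves
$\partial_\ell\psi=\frac32\psi''+V\psi$. The modular transformation gives
$\eta(\ell)=\sqrt{\pi/\ell}\;\eta(L)$ and
\begin{equation}\label{modular}
U(\theta,\ell)=\frac5{12\ell}-\frac5{24}\sum_{n\in\Z}\kappa_\ell(\theta-n\pi),\qquad
\kappa_\ell(t)=\frac1{t^2}-\frac{(\pi/\ell)^2}{\sinh^2(\pi t/\ell)}\ge0 .
\end{equation}

Two hypergeometric facts will be used. The generator of \eqref{sde0} is
$\mathcal A=\frac32\partial^2+\frac12\cot\theta\,\partial$. The even solution of
$\mathcal Au=hu$ with $u(0)=1$ is
${}_2F_1(\frac16+iy,\frac16-iy;\frac23;\sin^2\frac\theta2)$. Evaluating it at $\pi$,
\begin{equation}\label{Th}
T_y:=E[e^{-h\tau}]=\frac{\sqrt3}{2\cosh\pi y}.
\end{equation}
Next, let $g\in\{\frac16,\frac56\}$, so that $g(g-1)=-\frac5{36}$. For $p>0$, the
solution $x^g(1+O(x^2))$ of $\phi_{xx}=(p^2-\frac5{36}\sinh^{-2}x)\phi$ is asymptotic
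at $+\infty$ to $j_g(p)e^{px}$, where
\begin{equation}\label{jost}
j_g(p)=\frac{2^{g-1}\,\Gamma(g+\frac12)\,\Gamma(p)}{\sqrt\pi\;\Gamma(p+g)} .
\end{equation}

\section{A trace formula}\label{s.trace}

\begin{proposition}\label{trace}
Let $f\ge0$ be measurable. The image under $\cp$ of the measure $f(L(K))\,\m(dK)$ on
packets in $S_+$ has density
\[ \prod_{n\ge1}(1-e^{-ns})\;\bar\m\big[f(L(K,K+s))\big]. \]
\end{proposition}

{\bf Proof.} By a monotone class argument we may take $f$ bounded and continuous.
Fix $h>0$. For $F\in\U$ and $\cp(K)=0$, let
\[ {\bf k}(F,K)=\int_0^\infty e^{-hs}f(L(F,K+s))\,ds. \]
By uniqueness of Laplace transforms, it suffices to prove that
\begin{equation}\label{tr}
\int{\bf k}(F_K,K)\,\bar\m(dK)
=\int_{K\subset S_+}\frac{f(L(K))\,e^{-h\cp(K)}}{\prod_{n\ge1}(1-e^{-n\cp(K)})}\,\m(dK).
\end{equation}
By \eqref{dom}, ${\bf k}(F,K)\le Ce^{-hd(K)}$, which is integrable. By Lemma
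\ref{cont} and Fubini's theorem, ${\bf k}(\cdot,K)$ is continuous at $F_K$ for almost
every $K$.

Let $\alpha(F)\in\R^N$ be the vector of coefficients of
$\zeta^2,\dots,\zeta^{N+1}$ in $F(\zeta)$. By \eqref{comp}, for $K$ in $S_+$,
\[ \alpha(F_{\phi_F(K)})=\Lambda_K\,\alpha(F)+\alpha(F_K), \]
where $\Lambda_K$ is triangular with diagonal entries $e^{-n\cp(K)}$, $1\le n\le N$.
Conformal invariance therefore gives, for every $F\in\U$ and $G\ge0$,
\begin{multline}\label{star}
\int{\bf k}(F,K)\,G(\alpha(F_K))\,\bar\m(dK)\\
=\int_{K\subset S_+}f(L(K))\,e^{-h\cp(K)}\,
G\big(\Lambda_K\alpha(F)+\alpha(F_K)\big)\,\m(dK).
\end{multline}

Let $\Pi(\zeta)=\zeta+t_1\zeta^2+\dots+t_N\zeta^{N+1}$. For $F\in\U$, the map
$t\mapsto\alpha(\Pi\circ F)$ is an affine bijection of $\R^N$, and
$\Pi\circ F\in\U$ for small $t$. Hence $B=\alpha(\U)$ is open.

Fix $\delta>0$, and choose a compact set $\mathcal K\subset\U$ such that
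$\bar\m[e^{-hd};F_K\notin\mathcal K]<\delta$. By compactness, we can take
$N>1/\delta$ so large that two elements of $\mathcal K$ with close enough vectors
$\alpha$ are within $\delta$ of each other. Using the maps $\Pi\circ F$, choose
$F^a\in\U$ measurably in $a\in B$, with $\alpha(F^a)=a$. When $a$ is near
$\alpha(\mathcal K)$, take for $F$ an element of $\mathcal K$ with $\alpha(F)$ nearest
to $a$. Then, for small $\eps$,
\begin{equation}\label{sel}
F\in\mathcal K,\quad|a-\alpha(F)|<\eps\quad\Longrightarrow\quad\|F^a-F\|<2\delta.
\end{equation}

Let $\varrho_\eps$ be the uniform probability density on the $\eps$-ball of $\R^N$.
Apply \eqref{star} with $F=F^a$ and $G=\varrho_\eps(a-\cdot)$, and integrate over
$a\in B$. By \eqref{sel}, for small $\eps$ the resulting left side differs from the
left side of \eqref{tr} by at most
\[ C\delta+\int\sup_{\|F-F_K\|<2\delta}|{\bf k}(F,K)-{\bf k}(F_K,K)|\,\bar\m(dK). \]
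This tends to $0$ with $\delta$, by dominated convergence.

On the right side we get the factor
\[ \int_B\varrho_\eps\big(a-\Lambda_Ka-\alpha(F_K)\big)\,da\le\frac1{\det(I-\Lambda_K)}
=\prod_{n\le N}\frac1{1-e^{-n\cp(K)}}. \]
Equality holds for small $\eps$ provided the fixed point of
$a\mapsto\Lambda_Ka+\alpha(F_K)$ lies in $B$. It does. Indeed, $e^{-\cp(K)}F_K$ maps
the closed disk into the open disk, so its Koenigs linearizing function $F^*$ belongs
to $\U$, and $\alpha(F^*)$ is the fixed point. Let $\eps\to0$, using Fatou's lemma,
and then $\delta\to0$, using monotone convergence in $N$. This gives \eqref{tr}. \qed

\section{The law of the extremal distance}\label{s.law}

Fix $y>0$ and put
\[ m_k[f]=\int_{K\subset S_+}f(L(K))\,e^{-h\cp(K)}\,\mu^{\otimes k}(dK). \]
Note that $0<m_1[1]\le1/(\pi h)$. By \eqref{lift} and Proposition \ref{trace}, the
left side in Theorem \ref{exact} equals $m_k[f]$.

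\subsection{Factorization}

\begin{lemma}\label{factor}
We have $m_k[f]=m_1[f]\,m_1[\Ex^k]/m_1[1]^2$.
\end{lemma}

{\bf Proof.} In a rectangle with extremal distance $L$, integrate
$f(L_{\rm left})g(L_{\rm right})$ over packets, where $L_{\rm left}$ and
$L_{\rm right}$ refer to the two regions beside the packet. Call the result
$(f*g)(L)$. By reflection $f*g=g*f$, and $1*1=\Ex^k$.

Now integrate $f(L(K))\,g(L(K,\gamma))\,e^{-h\cp(\gamma)}$ over pairs $K<\gamma$ in
$S_+$. Integrating first in $\gamma$ gives $m_k[f]\,m_1[g]$, by \eqref{comp}.
Integrating first in $K$ gives $m_1[f*g]$. Hence $m_k[f]\,m_1[1]=m_k[1]\,m_1[f]$ and
$m_k[1]\,m_1[1]=m_1[\Ex^k]$. \qed

\subsection{Exploring with $\mathrm{SLE}_6$}

Run $\mathrm{SLE}_6$ in $(0,\ell)\times(0,\pi)$ from the lower left corner until it
hits the top or the right side. At each time, map the unexplored domain onto a
rectangle of height $\pi$, sending the rightmost explored point of the bottom side to
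the lower left corner and the other three corners to corners. Choose the time $t$ so
that the width is $\ell-t$. Then the height $\theta_t$ of the image of the tip solves
\begin{equation}\label{sde}
d\theta_t=\sqrt3\,dB_t+\tfrac12(\log\vartheta)'(\theta_t,\ell-t)\,dt,
\end{equation}
with instantaneous reflection at $0$.

To see this, exchange the two axes. Let $W_u$ be the half-plane driving function, let
$\Phi_u$ map the half-plane onto $(0,\pi)\times(0,\ell_u)$, and let
$\theta=\Phi_u(W_u)$. Points of the rectangle move along a vector field that has a
pole of residue $2\Phi_u'(W_u)^2$ at $\theta$, is tangent to three sides, and has
constant imaginary part on the fourth. This field is
\[ 2\Phi_u'(W_u)^2\big[\zeta(z-\theta)+\zeta(z+\theta)\big],\qquad
\zeta(z)=\tfrac12(\log\vartheta)'(z/2,\ell_u). \]
Since $\Im\zeta=-1/2$ on the top side, $dt=2\Phi_u'(W_u)^2du$. The usual computation
\cite{LSW1} gives $(\partial_u\Phi_u)(W_u)=-3\Phi_u''(W_u)+2\Phi_u'(W_u)^2\zeta(2\theta)$,
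and the first term cancels the It\^o correction. This is \eqref{sde}. The time spent
at $0$ is zero, as it is in the half-plane. In $S_+$, the same computation gives
\eqref{sde0}, and $t$ is then the increase of $\cp$.

Let $Tf(L)$ be the expectation of $f$ at the final extremal distance, on the event
that the top side is hit first. Put $\omega(\ell)=e^{\ell/24}\sqrt{\eta(\ell)}$ and
$\Theta=\vartheta/(2e^{-\ell/4}\sin\theta)$. The drifts in \eqref{sde} and
\eqref{sde0} differ by $3(\log\Theta^{1/6})'$, and $\Theta^{1/6}=\omega$ at $0$ and
$\pi$. Girsanov's theorem and the heat equation for $\vartheta$ give
\begin{equation}\label{girs}
Tf(L)=E\Big[\frac{\omega(\ell-\tau)}{\omega(\ell)}\,
f\Big(\frac{\pi^2}{\ell-\tau}\Big)\,e^{\int_0^\tau U(\theta_t,\ell-t)dt};\ \tau<\ell\Big].
\end{equation}

{\bf Proof of Theorem \ref{exact}.} By Lemma \ref{factor}, it suffices to show that
$m_1$ is a constant multiple of $\Psi_y$.

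Let $K$ be the hull of $\mathrm{SLE}_6$ in $S_+$, from the lower corner until it hits
the top. Integrate $f(L(K,\gamma))e^{-h\cp(\gamma)}$ over $K$ and over $\gamma$ with law
$\mu$. Fixing $K$ and using \eqref{Th} gives $T_y\,m_1[f]$. Fixing $\gamma$ and using
locality \cite{LSW1} gives $m_1[Tf]$. So $m_1[Tf]=T_y\,m_1[f]$.

In the variable $\ell$, write $m_1(d\ell)=e^{-h\ell}\omega(\ell)\rho(d\ell)$. By
\eqref{Th}, the $P_y$-law of $\tau$ is that of the exit time of a Brownian motion with
drift from an interval. It has a bounded density with an exponential tail. By
\eqref{girs}, $\rho$ therefore has a density, which satisfies
\begin{equation}\label{harm}
\rho(\ell)=E_y\big[e^{\J(\ell)}\rho(\ell+\tau)\big],\qquad
\J(\ell)=\int_0^\tau U(\theta_t,\ell+\tau-t)\,dt .
\end{equation}
Since $\cp(\gamma)\ge\pi^2/L(\gamma)$, the masses $\rho([\ell,\ell+1])$ are bounded for
$\ell\ge1$. By \eqref{harm}, so is the density.

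Let $\tau_n$ be the duration of the first $n$ pieces of $X$, and let
$\J_n(\ell)=\int_0^{\tau_n}U(X_t,\ell+t)dt$. Iterating \eqref{harm} gives
$\rho(\ell)=E_y[e^{\J_n(\ell)}\rho(\ell+\tau_n)]$. For $\ell\ge1$ we have
$\J_n(\ell)=O(e^{-2\ell})$, uniformly in $n$. Also, the total variation distance between
$\ell+\tau_n$ and $\ell'+\tau_n$ tends to $0$ as $n\to\infty$. It follows that $\rho$ has
a limit $\rho(\infty)$. Letting $n\to\infty$ gives $\rho=\rho(\infty)\,\Xi_y$. \qed

\medbreak
Note that $\Xi_y$ satisfies \eqref{harm}, and that by \eqref{modular},
\begin{equation}\label{upper}
e^{\J_n(\ell)}\le(1+\tau_n/\ell)^{5/12}.
\end{equation}

\section{The constant}\label{s.const}

By Stirling's formula, $\log R(x)=-1/(12x)+O(x^{-2})$. Hence
\[ \G(x)=\lim_{n\to\infty}(n/3)^{1/4}\prod_{j<n}R(x+j/3) \]
exists, and $\G(x)\sim x^{1/4}$ in $|\arg x|\le5\pi/6$. We have
$\G(x)=R(x)\G(x+\frac13)$ and $A(\lambda)=\G(\nu_\lambda/6)/\G(1/6)$.

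\begin{lemma}\label{limit}
Write $\sigma=y\ell/\pi$. For large $y$, $\Xi_y(\ell)\le C(1+\sigma^{-5/12})$. As
$y\to\infty$, $\Xi_y(\ell)\to\sigma^{-1/4}\G(\sigma)$, locally uniformly in $\sigma>0$.
\end{lemma}

{\bf Proof.} By \eqref{Th}, $y\tau/\pi\to1/3$ in $L^2(P_y)$. Let $\phi$ and $\chi$ solve
$\phi''=(y^2-\frac5{36}\sin^{-2}\theta)\phi$, with $\phi=\theta^{1/6}(1+O(\theta^2))$ at
$0$ and $\chi\sim(\pi-\theta)^{5/6}$ at $\pi$. Let $W=\phi'\chi-\phi\chi'$. Under $P_y$ the
process $\theta$ is a Doob transform, with expected occupation density
$g=\frac23\phi\chi/W$. From any other starting point, the density is at most $g$. The
Liouville--Green approximation, with Bessel functions near the endpoints
\cite[Chapters 6 and 12]{Ol}, gives
\begin{equation}\label{occ}
|3y\,g(\theta)-1|\le C(1+y\sin\theta)^{-2}.
\end{equation}

\emph{Large $\sigma$.} By \eqref{modular} and the Fourier series of $U$, we have
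$|U|\le C\ell^{-2}$ and
\[ |U|+\ell|\partial_\ell U|\le Cw_\ell(\theta),\qquad
w_\ell=\ell^{-1}+(\ell^2+\sin^2\theta)^{-1}. \]
The function $w_\ell$ decreases in $\ell$, and $\int_0^\pi w_\ell\le C/\ell$. Let
$Y=\int_0^\tau w_\ell(\theta_t)dt$. By \eqref{occ} and the Markov property,
$E_yY^n\le n!\,(C/\sigma)^n$. Moreover $|\J|\le CY$ and
\[ \Big|\J-\int_0^\tau U(\theta_t,\ell)\,dt\Big|\le C\,Y\tau/\ell . \]
Since $U$ has mean zero in $\theta$, the last integral has expectation
$\int U\,(g-\frac1{3y})\,d\theta=O(\sigma^{-2})$. Altogether
$E_ye^{\J}=1+O(\sigma^{-2})$ for large $\sigma$.

With probability at least $1/2$, we have $\J\ge-1$ and $y\tau/\pi\ge1/6$. So for a large
constant $C_1$, the function $1+C_1/\sigma$ is a supersolution of \eqref{harm} and
$1-C_1/\sigma$ is a subsolution, on some range $\sigma\ge\sigma_0$. Iterating,
\begin{equation}\label{large}
|\Xi_y(\ell)-1|\le C_1/\sigma\qquad(\sigma\ge\sigma_0).
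\end{equation}
For $\sigma<\sigma_0$, iterate \eqref{harm} until $y(\ell+\tau_n)/\pi$ first exceeds
$\sigma_0$. The overshoot has bounded mean, so \eqref{upper} gives the first claim.

\emph{Fixed $\sigma$.} Insert \eqref{modular} in $\J$. The first term contributes
$\frac5{12}\log(1+\tau/\ell)$, which tends to $\frac5{12}\log(1+\frac1{3\sigma})$. In the
sum, the terms $n\ne0,1$ contribute $O(\tau)$. Since $\kappa_\ell(t)\le t^{-2}$, the times
with $\sin\theta_t>M/y$ contribute $O(1/M)$ in mean, by \eqref{occ}. With probability
tending to one, the visits to $[0,M/y]$ occur within time $o(1/y)$ of $0$, and those to
$[\pi-M/y,\pi]$ within time $o(1/y)$ of $\tau$. So we may replace the sum by the
time-independent potential
\[ \kappa_{\ell+\pi/(3y)}(\theta)+\kappa_\ell(\pi-\theta). \]

By the Feynman--Kac formula, its contribution to $E_ye^\J$ is $W/\tilde W$. Here
$\tilde\phi,\tilde\chi,\tilde W$ are defined as before, with $\frac5{36}$ times this
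potential added to $y^2$. We evaluate the Wronskians at $\pi/2$, where
$W\sim2y\phi\chi$ and $\tilde W\sim2y\tilde\phi\tilde\chi$. On the scale $1/y$ near each
endpoint, the new potential replaces the inverse square by the inverse square of a
hyperbolic sine. Thus \eqref{jost} shows that $\phi/\tilde\phi$ and $\chi/\tilde\chi$ at
$\pi/2$ converge to $\Gamma(p+g)/(p^g\Gamma(p))$, with $(p,g)$ equal to
$(\sigma+\frac13,\frac16)$ and $(\sigma,\frac56)$ respectively. Multiplying the three
factors, we get, locally uniformly,
\[ E_ye^{\J}\to\Big(\frac{\sigma+1/3}{\sigma}\Big)^{1/4}R(\sigma). \]
Uniform integrability follows from \eqref{upper}. Now iterate \eqref{harm} $n$ times, let
$y\to\infty$, and then let $n\to\infty$ using \eqref{large}. \qed

\medbreak
In $\Psi_y[e^{-\lambda L}]$, substitute $\eta(\ell)=\sqrt{\pi/\ell}\,\eta(L)$. The exponent
becomes $-\pi y(\frac32\sigma+\nu_\lambda^2/(24\sigma))$, which is maximal at
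$\sigma=\nu_\lambda/6$. Laplace's method and Lemma \ref{limit} give, for $\lambda>-1/24$
and $y\to+\infty$,
\begin{equation}\label{real}
\Psi_y[e^{-\lambda L}]\sim\pi\sqrt{2/3}\;\G(\nu_\lambda/6)\,y^{-5/4}\,e^{-\pi\nu_\lambda y/2}.
\end{equation}

\section{The error term}\label{s.error}

To invert the Laplace transform in Theorem \ref{exact}, we need \eqref{real} for complex
$y$, with an error bound. We get it from a difference equation in $y$. Let
$\Sigma=\{|y|\ge1,\ |\arg y|\le\pi/3\}$, and write $p=-iy$.

\subsection{The Lam\'e heat equation}

Consider the two equations
\begin{equation}\label{lame}
\pm\,\partial_\ell\psi=\tfrac32\psi''+V\psi ,
\end{equation}
which we call $(+)$ and $(-)$. Near $0$, a solution has the form
$\psi^\flat(\ell)\theta^{1/6}+\psi^\sharp(\ell)\theta^{5/6}+O(\theta^{7/6})$. We call
$(\psi^\flat,\psi^\sharp)$ its \emph{data} at $0$. The data at $\pi$ are defined using
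$\pi-\theta$.

In the variables $u=\psi/\sin^{1/6}\theta$ and $v=\int\sin^{-1/3}\theta\,d\theta$, the
equations read
\[ \tfrac32u_{vv}=\sin^{2/3}\theta\,\big(\pm\partial_\ell-U+\tfrac1{24}\big)u. \]
The coefficients are now bounded, and the data are ordinary Cauchy data up to a constant
factor. Suppose that Cauchy data at some point are analytic and bounded by $1$ in a disk
$|\ell-\ell_0|<\delta\le1$, where $|U|\le C\delta^{-2}$. Solve in $v$ by Picard iteration,
along a path of bounded length. By Cauchy's estimate, the $n$th term at $\ell_0$ is at most
$C^n(n/\delta+\delta^{-2})^n/(2n)!$. So there is a unique solution analytic in $\ell$, and
\begin{equation}\label{side}
|u|+|u_v|\le e^{C/\delta}\quad\text{at }\ell_0 .
\end{equation}

Let $\varphi$ solve $(+)$ with data $(F,0)$ at $0$, and let $\mathcal SF$ be its $\flat$
datum at $\pi$. Let $\psi$ solve $(-)$ with data $(0,G)$ at $\pi$, and let $-\mathcal S^*G$
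be its $\sharp$ datum at $0$. By symmetry, the two endpoints can be exchanged. Green's
formula gives
\begin{equation}\label{green}
\frac d{d\ell}\int_0^\pi\varphi\psi\,d\theta=(\mathcal SF)\,G-F\,(\mathcal S^*G).
\end{equation}
We will also use these operators in the variable $L$. Put
$\beta(p)=(p+\frac13)/(pR(p))$.

\begin{lemma}\label{shift}
The function $\Xi_y(\ell)$ extends analytically to $y\in\Sigma$, $|\arg\ell|\le\pi/3$, and
\begin{equation}\label{crude}
|\Xi_y(\ell)|\le\exp(C|y\ell|+C|L|).
\end{equation}
If $y\pm i/3\in\Sigma$, then $G_p(L)=\ell^{7/4}e^{-3y^2\ell/2}\,\Xi_y(\ell)$ satisfies
\begin{equation}\label{Gshift}
\sqrt3\,\mathcal S^*G_p=\beta(p)\,G_{p+1/3}+\beta(-p)\,G_{p-1/3}.
\end{equation}
\end{lemma}

{\bf Proof.} \emph{Series solutions.} Put $\theta=ix$, $z=e^{-2x}$ and $w=e^{-2(\ell-x)}$.
Then $V=-\frac56\sum_{n\ge1}n(z^n+w^n)/(1-z^nw^n)$. We look for a solution of $(-)$ of the
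form
\[ \psi_p=e^{-px+3p^2\ell/2}\sum_{m,n\ge0}c_{m,n}z^mw^n,\qquad c_{0,0}=1. \]
The equation says that $(6(m-n)^2+6p(m-n)+2n)\,c_{m,n}$ is the coefficient of $z^mw^n$ in
$V\sum c_{m,n}z^mw^n$. If $\pm y\in\Sigma$, the first factor has modulus at least
$(m+n)/2$. Hence $\sum|c_{m,n}|t^{m+n}$ is majorized by the solution of
\[ t\,\mathcal M'(t)=\frac{10}3\sum_{n\ge1}\frac{nt^n}{1-t^{2n}}\,\mathcal M(t),
\qquad\mathcal M(0)=1, \]
and $\mathcal M(t)\le e^{C/(1-t)}$. So the series converges for $|z|,|w|<1$. The recursion
is invariant under $(m,n,p)\mapsto(n,m,\frac13-p)$, which gives
\begin{equation}\label{sym}
\psi_p(\ell-x,\ell)=e^{x/3-\ell/6}\,\psi_{1/3-p}(x,\ell).
\end{equation}

For large $\Re\ell$, continue $\psi_p$ from $x=1$ to $x=0$. After division by
$e^{3p^2\ell/2}$, its data are $i\pi$-periodic in $\ell$, and bounded by \eqref{side}. They
are therefore power series in $e^{-2\ell}$, whose constant terms follow from \eqref{jost} by
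taking Wronskians. In the coordinate $x$, the data are thus
\begin{equation}\label{data}
\big(3p\,j_{5/6}(p)\,\mathfrak a_p,\ -3p\,j_{1/6}(p)\,\mathfrak b_p\big),
\end{equation}
where $\mathfrak a_p$ and $\mathfrak b_p$ are $e^{3p^2\ell/2}$ times power series in
$e^{-2\ell}$ with constant term $1$.

\emph{Identification.} Let $y>0$. Let $\mathbf C=(C_{ij})$ be the matrix of operators taking
data at $0$ to data at $\pi$ for $(-)$. By symmetry $\mathbf C^2=I$, and
$C_{22}=-\mathcal S^*$. In the upper half-plane, $\psi_p(\theta+\pi)=e^{\pi y}\psi_p(\theta)$.
So its data $\mathbf d$ in the coordinate $\theta$ satisfy
\[ \mathbf{Cd}=e^{\pi y}\Delta\mathbf d,\qquad\mathbf C\Delta\mathbf d=e^{-\pi y}\mathbf d,
\qquad\Delta=\operatorname{diag}(e^{i\pi/6},e^{5i\pi/6}). \]
Eliminating the off-diagonal entries gives $C_{11}\mathfrak a_p=T_y^{-1}\mathfrak a_p$ and
$\mathcal S^*\mathfrak b_p=T_y^{-1}\mathfrak b_p$. The same holds for $-p$. On series
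$\sum_nc_ne^{-(3y^2/2+2n)\ell}$, both operators are triangular, with the distinct diagonal
entries $\frac2{\sqrt3}\cosh(\pi\sqrt{y^2+4n/3})$. Their eigenvectors are therefore unique,
and $\mathfrak a_{-p}=\mathfrak a_p$, $\mathfrak b_{-p}=\mathfrak b_p$.

We claim that $\mathfrak b_p=e^{-3y^2\ell/2}\Xi_y$. By its definition, $\Xi_y$ is analytic in
$e^{-2\ell}$. Write $U=\sum U_n(\theta)e^{-2n\ell}$. Let $\mathcal R_h$ be the resolvent of
\eqref{sde0} killed at $\pi$, and let $u_h(\theta)=E^\theta[e^{-h\tau}]$. By the Markov
property, the coefficient of $e^{-2N\ell}$ in $E[e^{-h\tau+\J(\ell)}]$ is
\[ \sum_{n_1+\dots+n_j=N}
\big(\mathcal R_hU_{n_1}\mathcal R_{h+2n_1}U_{n_2}\cdots U_{n_j}u_{h+2N}\big)(0). \]
The kernel of $\mathcal R_h$ is symmetric with respect to $\sin^{1/3}\theta\,d\theta$, and
$u_h$ is its flux at $\pi$. Read backwards, this sum is the flux at $\pi$ of the $N$th term of
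the series solution of $(-)$ that is absorbed at $\pi$ and has flux $e^{-3y^2\ell/2}$ at $0$.
In other words, the map $G\mapsto E[e^{-\tau/24+\J(\ell)}G(\ell+\tau)]$ inverts $\mathcal S^*$
on such series. By \eqref{harm}, $e^{-3y^2\ell/2}\Xi_y$ is an eigenvector of $\mathcal S^*$ with
eigenvalue $T_y^{-1}$. The claim follows by uniqueness.

\emph{The other pair of sides.} By \eqref{modular}, if $\psi$ solves $(-)$, then
\[ \psi^*(\theta,L)=\ell^{11/12}e^{x^2/6\ell}\,\psi(ix,\ell),\qquad x=\ell\theta/\pi, \]
solves $(-)$ in the variables $(\theta,L)$. At $\theta=\pi/2$ we have $z=w=e^{-\ell}$, where the
majorant applies. Continue $\psi_p^*$ from there to $\theta=0$, using \eqref{side} with
$\delta^{-1}=10(1+|y\ell|)$. On such a disk in $L$, the quantity $y^2\ell$ varies by
$O(|y\ell|)$. This gives the analytic extension and \eqref{crude}.

Finally, let $\psi=j_{5/6}(p)\psi_{-p}+j_{5/6}(-p)\psi_p$. By \eqref{data} its data at $x=0$ are
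$(0,\mathfrak b_p)$. By \eqref{sym}, \eqref{data} and the identity
\[ 3(p+\tfrac13)\,j_{1/6}(p+\tfrac13)\,j_{5/6}(p)=\beta(p)/\sqrt3, \]
its $\sharp$ datum at $x=\ell$ is
$-e^{-\ell/6}(\beta(p)\mathfrak b_{p+1/3}+\beta(-p)\mathfrak b_{p-1/3})/\sqrt3$. Passing to
$\psi^*$ multiplies the two $\sharp$ data by $\pi^{-5/6}\ell^{7/4}$ and
$\pi^{-5/6}\ell^{7/4}e^{\ell/6}$ respectively. This is \eqref{Gshift}. \qed

\subsection{The difference equation}

We need two bounds on $\Psi_y$. The first concerns a half-strip $|\Im y|\le1$, $\Re y\ge y_0$.
By \eqref{Th}, $E[e^{C/\tau_n}]<\infty$ for large $n$. So by \eqref{upper} and \eqref{crude},
the identity $\Xi_y(\ell)=T_y^{-n}E[e^{-h\tau_n+\J_n}\Xi_y(\ell+\tau_n)]$ extends to the
half-strip. It gives $|\Xi_y(\ell)|\le(1+\ell^{-5/12})e^{C|y|(1+\ell)}$ for $\ell>0$. Hence in
the half-strip, for $\Re\lambda\ge-1/24$, the integral $\Psi_y[e^{-\lambda L}]$ converges and is
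$O(e^{C|y|})$.

For the second, let $f$ be analytic in $|\arg L|\le\pi/3$. Suppose that $f=O(e^{-m|L|})$ at
infinity, with $m$ large, and that $f=O(e^{C|\ell|})$ near $L=0$. Integrating along
$\arg\ell=-\arg y$ and using \eqref{crude}, we extend $\Psi_y[f]$ to $y\in\Sigma$, $|y|\ge y_0$,
with
\begin{equation}\label{rem}
\Psi_y[f]=O(e^{-c\sqrt m\,|y|}).
\end{equation}

Next we apply $\mathcal S$ to exponentials. By \eqref{side} and periodicity, there are entire
functions $e_n$ such that
\[ \sqrt3\,\mathcal S\big[\sqrt{\eta(L)}\,e^{-\lambda L}\big]
=\sqrt{\eta(L)}\,e^{-\lambda L}\sum_{n\ge0}e_n(\lambda)e^{-2nL}. \]
The last sum is $O(e^{C|\ell|})$ as $L\to0$ in the sector, with $C$ independent of $\lambda$. To
find $e_0$ and $e_1$, write $\varphi=\vartheta^{1/6}u$. Equation $(+)$ becomes
$\partial_Lu=\mathcal Au+2e^{-2L}\sin2\theta\,u'+\cdots$. With
$u=e^{-\lambda L}(u_0+e^{-2L}u_1+\cdots)$, we get $(\mathcal A+\lambda)u_0=0$ and
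$(\mathcal A+\lambda+2)u_1=-2\sin2\theta\,u_0'$. Direct substitution shows that
\[ u_1=\frac{4\lambda(1+2\cos2\theta)\,u_0-10\sin2\theta\;u_0'}{24\lambda-15} \]
is a solution. At both endpoints, $u_1/u_0=4\lambda/(8\lambda-5)$. Together with \eqref{Th}, this
gives
\begin{equation}\label{e01}
e_0(\lambda)=2\cos\frac{\pi\nu_\lambda}6,\qquad
e_1(\lambda)=\frac{4\lambda}{8\lambda-5}\,\big(e_0(\lambda)-e_0(\lambda+2)\big).
\end{equation}

Up to a fixed constant, $\Psi_y[f]=\int_0^\infty\sqrt{\eta(L)}\,f(L)\,G_p(L)\,dL$. Integrate
\eqref{green} in the variable $L$, with $F=\sqrt\eta\,e^{-\lambda L}$ and $G=G_p$. By
\eqref{side} and \eqref{crude}, the boundary terms vanish if $y$ is in the half-strip and
$\Re\lambda$ is large. The resulting identity extends analytically to $\Re\lambda>-1/24$. Put
\[ M(y,\lambda)=p\,\G(p)\,\Psi_y[e^{-\lambda L}]. \]
We have $(p+\frac13)\G(p+\frac13)=\beta(p)\,p\,\G(p)$. By the reflection formula for $\Gamma$,
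\[ \beta(-p)\beta(p-\tfrac13)=\coth(\pi y)\coth(\pi(y-i/3))=:v(y). \]
So \eqref{Gshift} yields, for every large $m$,
\begin{equation}\label{diff}
M(y+\tfrac i3,\lambda)+v(y)M(y-\tfrac i3,\lambda)
=\sum_{n<m}e_n(\lambda)M(y,\lambda+2n)+O(e^{-c\sqrt m\,|y|}).
\end{equation}
By \eqref{rem}, the remainder is analytic, with this bound, for all large $y\in\Sigma$.

\begin{proposition}\label{expand}
There is a constant $c_0\ne0$ such that the following holds. Let $\eps>0$ and
$-1/24<\lambda\le\lambda_0$. Then $M(\cdot,\lambda)$ extends analytically to all large $y$ with
$|\arg y|\le\pi/4$, and uniformly in $y$ and $\lambda$,
\[ M(y,\lambda)=c_0\sum_jd_j(\lambda)A(\lambda+2j)\,e^{-\pi\nu_{\lambda+2j}y/2}
+O\big(e^{-\pi(\nu_\lambda+4-\eps)\Re y/2}\big). \]
The sum is over the $j\ge0$ with $\nu_{\lambda+2j}<\nu_\lambda+4-\eps$. Its coefficients are
bounded, with $d_0=1$ and $d_1=-4\lambda/(8\lambda-5)$.
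\end{proposition}

{\bf Proof.} First, $M(\cdot,\lambda)$ extends to the sector $|\arg(y-y_0)|\le\pi/3$ and is
$O(e^{C|y|})$ there. For large $\Re\lambda$ this is \eqref{rem}. If it holds for $\lambda+2n$,
$n\ge1$, then \eqref{diff} extends $M(\cdot,\lambda)$ from the half-strip in $O(|y|)$ vertical
steps with bounded coefficients. The bounds are uniform on bounded subsets of
$\Re\lambda>-1/24$.

Let $\hat M(t,\lambda)=\int_{y_0}^\infty M(y,\lambda)e^{\pi ty/2}dy$. By \eqref{real}, this is
holomorphic for $\Re t<\nu_{\Re\lambda}$. Expand $v$ in powers of $e^{-2\pi y}$. For very
negative $\Re t$, shifting contours in \eqref{diff} gives
\begin{multline}\label{lap}
\Big(2\cos\frac{\pi t}6-2\cos\frac{\pi\nu_\lambda}6\Big)\hat M(t,\lambda)\\
=\sum_{1\le n<m}\Big(e_n(\lambda)\hat M(t,\lambda+2n)+v_n(t)\hat M(t-4n,\lambda)\Big)+H_m(t,\lambda).
\end{multline}
Here the $v_n$ are entire, and $H_m$ is holomorphic for $\Re t<t_m$, where $t_m\to\infty$. Use
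downward induction on $\lambda$ and upward induction on $\Re t$. We find that $\hat M$ is
meromorphic on $\mathbb C\times\{\Re\lambda>-1/24\}$. Its polar set is a locally finite union of
some of the connected curves
\[ t=\pm\nu_{\lambda+2j}+4n,\qquad j\ge0,\ n\in\Z. \]
For large real $\lambda$, a curve with the minus sign or with $n<0$ enters the region
$\Re t<\nu_\lambda$, because $\nu_{\lambda+2j}-\nu_\lambda\to0$. Such a curve is not polar.

So for real $\lambda$ all poles are real, and those below $\nu_\lambda+4$ are among the
$\nu_{\lambda+2j}$. By \eqref{lap} they are simple for generic $\lambda$. Since these curves do
not meet, they are simple for all $\lambda$, with continuous residues. The residue at
$\nu_\lambda$ is given by \eqref{real}. That at $\nu_{\lambda+2}$ then follows from \eqref{lap}
and \eqref{e01}.

It remains to invert the transform. Rotating the ray of integration shows that $M(y,\lambda)$ is
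a constant times the integral of $\hat M(t,\lambda)e^{-\pi ty/2}$ over the boundary of a sector
$|\arg(t+C)|\le\pi/5$. Move the part with $\Re t\le t_1$ to the line $\Re t=t_1$. Since
$\tan(\pi/5)<1$, the new contour contributes $O(e^{-ct_1\Re y})$ for $|\arg y|\le\pi/4$, which
is negligible when $t_1$ is large. Take the residues at the poles below a point $t_*$ slightly
smaller than $\nu_\lambda+4$. Enclose the other poles in a thin contour around $[t_*,t_1]$. If
$t_*$ and $t_1$ avoid the candidate poles, then \eqref{lap} bounds $\hat M$ on these contours,
locally uniformly for $\lambda\in[-1/24,\infty)$. This gives the error term. \qed

\section{Non-intersection probabilities}\label{s.prob}

{\bf Proof of Theorem \ref{main}.} Let $\lambda>-1/24$ and $f=e^{-\lambda L}$, so that
$H(s)=(2\pi)^kQ_r(k,\lambda)$. In Theorem \ref{exact}, the factors $c_0$ and $p\,\G(p)$ cancel.
We have $\Ex^k=(16/\pi)^ke^{-kL}(1+\frac{4k}3e^{-2L}+\cdots)$, and the tail of this series is
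covered by \eqref{rem}. By Proposition \ref{expand}, the right side of Theorem \ref{exact} is
$(16/\pi)^k$ times
\begin{multline*}
e^{\pi y}\Big(A(k)e^{-\pi\nu_ky/2}
+\big(\tfrac{4k}3+d_1(k)\big)A(k+2)e^{-\pi\nu_{k+2}y/2}+\cdots\Big)\\
\times\Big(A(\lambda)e^{-\pi\nu_\lambda y/2}
+d_1(\lambda)A(\lambda+2)e^{-\pi\nu_{\lambda+2}y/2}+\cdots\Big).
\end{multline*}
The expansion holds up to a relative error $O(e^{-\pi(4-\eps)\Re y/2})$, and terms smaller than
this are omitted. Note that $\nu_{k+2}-\nu_k\le\sqrt{97}-7<3$.

The function $e^{-\pi Ny/2}$ is the Laplace transform, in the variable $3y^2/2$, of
$\pi N(24\pi s^3)^{-1/2}e^{-\pi^2N^2/24s}$. Since $\eta(s/2)=\sqrt{2\pi/s}\;\eta(r)$, it
contributes to $H(s)$ the term
\begin{equation}\label{inv}
\frac N{4\sqrt3}\,\frac{e^{-N^2r/48}}{\eta(r)}
=\frac N{4\sqrt3}\,e^{-r(N^2-4)/48}\big(1+O(e^{-2r})\big).
\end{equation}
An error $O(e^{-\pi N\Re y/2})$ is inverted on the line $\Re(y^2)=(\pi N/6s)^2$. There
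$\Re y\ge\max(\pi N/6s,\,|y|/\sqrt2)$, so the contribution is $O(r^Ce^{-r(N^2-4)/48})$.

The inversion shows that $H$ agrees almost everywhere with a continuous function. For bounded
continuous $f$, the function $H$ is continuous, by \eqref{dom}, \eqref{lift} and Lemma
\ref{cont}. This covers $\lambda\ge0$. For $\lambda<0$ it shows that $H$ is lower semicontinuous,
hence locally bounded. The same bound for a slightly smaller $\lambda$ gives uniform
integrability, hence continuity. So the expansion holds for every $s$.

The first term is $C(k,\lambda)e^{-r\xi(k,\lambda)}$. Let $a=\max(k,\lambda)$ and
$b=\min(k,\lambda)$. By concavity of $\nu$, the next exponent is $\xi'$, and it corresponds to
replacing $a$ by $a+2$. We have
\[ \xi'-\xi(k,\lambda)=1+(\nu_{a+2}-\nu_a)(\nu_b-2)/24<2, \]
so the correction in \eqref{inv} is of lower order. Therefore
\[ C'(k,\lambda)=
1_{\lambda\le k}\Big(\frac{4k}3-\frac{4k}{8k-5}\Big)\frac{\pi^4}{64}\,C(k+2,\lambda)
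-1_{\lambda\ge k}\,\frac{4\lambda}{8\lambda-5}\,C(k,\lambda+2). \]
This is positive for $\lambda<k$ and negative for $\lambda>k$. For $\lambda=k$, it equals
$(\frac{4k}3-\frac{8k}{8k-5})C(k,k+2)>0$.

All bounds are uniform as $\lambda\downarrow-1/24$, so monotone convergence gives the endpoint.
Finally, $r^{-1}\log Q_r(k,\lambda)$ is convex in $\lambda$, and its limit $-\xi(k,\lambda)$ has
slope $-\infty$ at $-1/24$. So it tends to $+\infty$ for $\lambda<-1/24$. \qed

\medbreak
{\bf Proof of Corollary \ref{cor}.} Two upcrossings have two channels exactly when they are
disjoint. Apply Proposition \ref{trace} with $w=1_{\gamma_1<\gamma_2}$. By \eqref{comp}, the
transform is $m_1[f]\,m_1[1]$. Lemma \ref{factor} with $k=1$ gives $m_1[1]^2=m_1[\Ex]$, so the
transform equals $\Psi_y[f]\,\Psi_y[\Ex]^2/\Psi_y[1]^3$. Its leading term has $N=\nu_\lambda+7$.
Inverting as above, the part of $Q_r(2,\lambda)$ coming from two channels is
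$O(e^{-r(\xi(2,\lambda)+1/2)})$. For $f=1$, the transform is asymptotic to $48e^{-4\pi y}$, and
\[ \P[\text{two channels}]=\frac{8\sqrt3}{\pi^2}\,r^2e^{-5r/4}\big(1+O(e^{-r})\big). \]

When there is at most one channel, $b_r$ and $Q_r(2,\lambda)$ involve the same random variable.
Also $Z_r^*=\frac r{2\pi}\sum_O\Ex(L(O))$. Since $L(O)\ge r/2$, we have
$\Ex(L)^\lambda=(16/\pi)^\lambda e^{-\lambda L}(1+O(e^{-r}))$. The first claim now follows from
Theorem \ref{main}, because $\xi'>\xi(2,\lambda)+1/2$. For the second, use
$\P[Z_r^*>0]=r^2Q_r(2,0)-\P[\text{two channels}]$. \qed

\section{Other exponents and exact values}\label{s.other}

Consider $l\ge2$ packets, consisting of $k_1,\dots,k_l$ independent upcrossings, and let
$k=\sum k_j$. Let $\mathcal D$ be the event that channels $O_1,\dots,O_l$ separate the packets in
a given cyclic order. Let $\lambda_1,\dots,\lambda_l\ge0$. Apply Proposition \ref{trace} to the
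union of the packets, putting the weights of $l-1$ channels into $w$. By \eqref{comp} and Lemma
\ref{factor}, Theorem \ref{exact} holds for
\[ H(s)=(2\pi/r)^k\,\E\big[e^{-\sum\lambda_jL(O_j)};\mathcal D\big], \]
with right side $\prod_j\Psi_y[e^{-\lambda_jL}]\,\Psi_y[\Ex^{k_j}]/\Psi_y[1]^2$. The inversion of
Section \ref{s.prob} then gives the following counterpart of \cite[Theorem 7.1]{LSW}.

\begin{theorem}
With $N=\sum_j(\nu_{k_j}+\nu_{\lambda_j}-2)$, as $r\to\infty$,
\[ \E\big[e^{-\sum\lambda_jL(O_j)};\mathcal D\big]\sim
\Big(\frac{8r}{\pi^2}\Big)^{k}\frac N{4\sqrt3}\,
\prod_jA(k_j)A(\lambda_j)\;e^{-r(N^2-4)/48}. \]
\end{theorem}

The same inversion applies to a single path, where it gives
$Q_r(1,\lambda)\sim C(1,\lambda)e^{-r\xi(1,\lambda)}$ for $\lambda\ge-1/24$. Theorem 1.1 of
\cite{CFSX} states that one upcrossing fails to disconnect the two circles with probability
\[ \frac{4r}{\sqrt3\,\pi\,\eta(r)}\sum_{n\ge1}n\sin\Big(\frac{\pi n}3\Big)e^{-n^2r/3}. \]
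Its leading coefficient is $2/\pi$, which agrees with our value of $C(1,0)$. By \eqref{inv},
their formula is equivalent to
\[ \frac{\Psi_y[\Ex]}{\Psi_y[1]}=\frac{4\sqrt3}{2\cosh2\pi y-1}. \]
For $k_j=1$ and $\lambda_j=0$, the transform above is the $l$th power of this function. Inverting
it term by term and summing over the cyclic orders gives a closed formula of the kind asked for
in \cite{CFSX}.

\begin{corollary}
Define $d_{l,n}$ by $\sum_nd_{l,n}x^n=\big(x/(1-x+x^2)\big)^l$. For all $l\ge2$ and $r>0$, the
probability that $l$ independent upcrossings are pairwise disjoint is
\[ \frac{(l-1)!}{\sqrt3\,\eta(r)}\Big(\frac{2\sqrt3\,r}\pi\Big)^l
\sum_{n\ge l}n\,d_{l,n}\,e^{-n^2r/3}. \]
\end{corollary}

\begin{thebibliography}{99}\small
\bibitem{ARS} M. Ang, G. Remy, X. Sun, The moduli of annuli in random conformal geometry,
arXiv:2203.06590.
\bibitem{AL} F. Atai, E. Langmann, Series solutions of the non-stationary Heun equation,
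arXiv:1609.02525.
\bibitem{AB} M. F. Atiyah, R. Bott, A Lefschetz fixed point formula for elliptic complexes I,
Ann. of Math. 86 (1967).
\bibitem{BB} M. Bauer, D. Bernard, SLE martingales and the Virasoro algebra, arXiv:hep-th/0301064.
\bibitem{BJ} G. Baverez, A. Jego, The CFT of SLE loop measures and the Kontsevich--Suhov
conjecture, preprint (2024).
\bibitem{CFSX} G. Cai, X. Fu, X. Sun, Z. Xie, Disconnection probability of Brownian motion on an
annulus, arXiv:2509.14073.
\bibitem{Dub} J. Dub\'edat, Critical percolation in annuli and $\mathrm{SLE}_6$, Comm. Math.
Phys. 245 (2004).
\bibitem{Dup} B. Duplantier, Conformal fractal geometry and boundary quantum gravity,
arXiv:math-ph/0303034.
\bibitem{FLNO} V. Fateev, A. Litvinov, A. Neveu, E. Onofri, Differential equation for four-point
correlation function in Liouville field theory and elliptic four-point conformal blocks,
arXiv:0902.1331.
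\bibitem{GMS} E. Gwynne, J. Miller, X. Sun, Almost sure multifractal spectrum of SLE,
arXiv:1412.8764.
\bibitem{JSW} S. Jin, X. Sun, B. Wu, Disk 2-point functions for conformal loop ensemble: a
derivation from the SLE loop CFT, arXiv:2611.27767.
\bibitem{Lstrict} G. F. Lawler, Strict concavity of the intersection exponent for Brownian motion
in two and three dimensions, Math. Phys. Electron. J. 4 (1998).
\bibitem{LSW1} G. F. Lawler, O. Schramm, W. Werner, Values of Brownian intersection exponents I:
Half-plane exponents, Acta Math. 187 (2001).
\bibitem{LSW2} G. F. Lawler, O. Schramm, W. Werner, Values of Brownian intersection exponents II:
Plane exponents, Acta Math. 187 (2001).
\bibitem{LSW3} G. F. Lawler, O. Schramm, W. Werner, Values of Brownian intersection exponents III:
Two-sided exponents, Ann. Inst. H. Poincar\'e Probab. Statist. 38 (2002).
\bibitem{LSWan} G. F. Lawler, O. Schramm, W. Werner, Analyticity of intersection exponents for
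planar Brownian motion, Acta Math. 189 (2002).
\bibitem{LSW} G. F. Lawler, O. Schramm, W. Werner, Sharp estimates for Brownian non-intersection
probabilities, arXiv:math/0101247.
\bibitem{LW} G. F. Lawler, W. Werner, Intersection exponents for planar Brownian motion, Ann.
Probab. 27 (1999).
\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{PT} B. Ponsot, J. Teschner, Liouville bootstrap via harmonic analysis on a noncompact
quantum group, arXiv:hep-th/9911110.
\bibitem{Ru} D. Ruelle, Zeta-functions for expanding maps and Anosov flows, Invent. Math. 34 (1976).
\bibitem{Zh} D. Zhan, Some properties of annulus SLE, arXiv:math/0607720.
\end{thebibliography}

\end{document}
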